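# Rational generators of $C(X)$ and rationally convex spheres in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of continuous functions on a compact space $X$ has $n$ rational generators if and only if $\dim X\le n$ and $X$ embeds in $\mathbb R^{2n}$. In $\mathbb C^2$, every compact set of dimension at most two can be moved by an arbitrarily small ambient homeomorphism to a set on which rational functions are dense in the continuous functions. In particular, $\mathbb C^2$ contains rationally convex 2-spheres and real projective planes.

## 1. Results

For a compact set $X\subset\mathbb C^n$, let $R(X)$ be the closure in $C(X)$ of the rational functions with no poles on $X$. If $R(X)=C(X)$, then $X$ is *rationally convex*: every point outside $X$ lies on an algebraic hypersurface that misses $X$ (see [St]).

Let $X$ be a compact Hausdorff space and $f=(f_1,\dots,f_n):X\to\mathbb C^n$ a continuous map. The $f_j$ are *rational generators* of $C(X)$ if the functions $r\circ f$, with $r$ rational and without poles on $f(X)$, are dense in $C(X)$. Equivalently, $f$ is a topological embedding and $R(f(X))=C(f(X))$. Dimension means covering dimension.

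**Theorem 1.** *Let $X$ be a compact Hausdorff space and $n\ge1$. Then $C(X)$ has $n$ rational generators if and only if $\dim X\le n$ and $X$ embeds in $\mathbb R^{2n}$. In that case the embeddings $f$ with $R(f(X))=C(f(X))$ form a dense $G_\delta$ in the space of all embeddings $X\to\mathbb C^n$, with the uniform topology.*

**Theorem 2.** *Let $X\subset\mathbb C^2$ be compact with $\dim X\le2$, and let $\varepsilon>0$. There is an isotopy of homeomorphisms $h_t$ of $\mathbb C^2$, with $h_0=\mathrm{id}$ and $|h_t(z)-z|<\varepsilon$, such that $R(h_1(X))=C(h_1(X))$.*

The embedding theorems of Whitney and Menger–Nöbeling now give the following.

**Corollary 3.**

1. *Every compact locally flat surface in $\mathbb C^2$ is topologically ambient isotopic to a rationally convex one. In particular, $S^2$ and $\mathbb{RP}^2$ have locally flat rationally convex embeddings in $\mathbb C^2$.*
2. *Every compact smooth $n$-manifold has a rationally convex topological embedding in $\mathbb C^n$.*
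3. *If $X$ is compact metrizable of finite dimension $d\ge1$, the least number of rational generators of $C(X)$ is $d$ if $X$ embeds in $\mathbb R^{2d}$, and $d+1$ otherwise.*

### Previous results

*Surfaces.* Duval and Sibony [DS] proved that compact Lagrangian submanifolds are rationally convex. Shafikov and Sukhov [SS1, SS2] extended this to Lagrangian surfaces with standard open Whitney umbrellas. Using constructions of Givental and of Nemirovski–Siegel [NS], they found two smooth rational generators on every closed surface except $S^2$ and $\mathbb{RP}^2$. These two surfaces have no Lagrangian embeddings with umbrellas. Moreover, a smoothly embedded sphere in $\mathbb C^2$ is never rationally convex, since it has no Stein neighbourhood basis [N].

Gupta and Shafikov [GS] asked whether there is a rationally convex topological 2-sphere in $\mathbb C^2$. Corollary 3 answers this question. A positive answer was announced in the preprint [BS], but the surface constructed there is not rationally convex. It meets the line $\{z_2=0\}$ in a graph, and contains a disc bounded by a Jordan curve in that line. By the argument principle, the plane domain inside this curve lies in the rational hull.

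*Higher dimensions.* Vodovoz and Zaidenberg [VZ] showed that $n+1$ polynomial generators suffice for $n$-dimensional polyhedra. Arosio, Samuelsson Kalm and Wold [ASW] obtained $n+1$ smooth ones for manifolds of dimension $n\le 11$. The number $n$ was known to suffice for rational generation on manifolds with a Lagrangian embedding in $\mathbb C^n$ (see [GS]). This class contains no simply connected closed manifold.

*Isotopy.* Cieliebak and Eliashberg [CE] characterized the smooth isotopy types of rationally convex domains in $\mathbb C^n$ for $n\ge3$. Their theorem fails in $\mathbb C^2$ [NS], even for $C^1$ domains [NRS]. Gompf [G] proved that a tame 2-complex in a complex surface acquires a Stein neighbourhood basis after a small topological isotopy. In $\mathbb C^2$, Theorem 2 gives the stronger property $R(X)=C(X)$, and it applies to all compact sets of dimension at most two.

Our generators are only continuous. We do not decide whether $C(S^2)$ has two smooth rational generators.

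### Method

Away from the zero set $D$ of a theta function $\theta$, a constant multiple of $\partial_j\theta/\theta$ approximates $\bar z_j$ with bounded error. After rescaling, the error is small. By Baire's theorem, it then suffices to move the $n$-skeleton of a coarse cubical grid off $D$.

In $\mathbb C^2$, a grid of mesh $N$ meets $D$ in $O(N^2)$ points per cell. These points can be removed by adding handles to $D$. On the other hand, by Freedman's theory, a suitable $D$ already has on the order of $N^4$ topologically trivial handles in each cube. We trade the latter for the former.

The use of Freedman's theory in Stein geometry is due to Gompf [G]. The idea of lowering the topological genus of a complex curve through knots of Alexander polynomial one is Rudolph's [R2]. For $n\ge3$ we use van Kampen's and Whitney's methods instead.

We write $\|h\|=\sup|h(x)-x|$ for the *displacement* of a map $h$ from a subset of $\mathbb C^n$ to $\mathbb C^n$.

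## 2. Necessity

Suppose $X\subset\mathbb C^n$ and $R(X)=C(X)$. To prove $\dim X\le n$, it suffices to extend every map $u:Y\to S^n$, with $Y\subset X$ closed, over $X$ [HW, Theorem VI 4].

First extend $u$ to an open neighbourhood $O$ of $Y$ in $\mathbb C^n$. Choose a rational function $r$ without poles on $X$ such that $|r|<1/2$ on $Y$ and $|r|>1$ on $X\setminus O$. Since $X$ is rationally convex, it has a Stein neighbourhood $U\subset O\cup\{|r|>1\}$ on which $r$ is holomorphic.

Let $\rho\ge0$ be a smooth strictly plurisubharmonic exhaustion of $U$ with $\rho<1/4$ on $X$. Let $\psi$ be a small Morse perturbation of $\rho+|r|^2$. It has regular values $b<b'$ with
$$Y\subset\{\psi\le b\}\subset O,\qquad X\subset\{\psi\le b'\}.$$
All critical points of $\psi$ have index at most $n$. So, up to homotopy, $\{\psi\le b'\}$ is obtained from $\{\psi\le b\}$ by attaching cells of dimension at most $n$. A map to $S^n$ extends over such cells. Hence $u$ extends over $X$. ∎

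## 3. Theta divisors

Let $\Lambda=\mathbb Z^n+i\mathbb Z^n$ and $\mathbb T=\mathbb C^n/\Lambda$. By a *theta function* we mean an entire function $\theta\not\equiv0$ such that
$$s(z)=|\theta(z)|e^{-\kappa|z|^2}$$
is $\Lambda$-periodic for some $\kappa>0$. Put $D=\{\theta=0\}$ and $M=\mathbb C^n\setminus D$. The periodic function $-\log s$ is strictly plurisubharmonic on $M$, so $D\neq\emptyset$.

We call $\theta$ *regular* if $d\theta\ne0$ on $D$. We may translate $D$ freely, by replacing $\theta$ with $\theta(z-a)e^{2\kappa\langle z,a\rangle}$.

**Lemma 4.** *Let $P$ be a polynomial and $\Omega\subset\mathbb C^n$ a smoothly embedded closed $2n$-ball. There are a regular theta function $\theta$ and a holomorphic embedding $\iota$ of a neighbourhood of $\Omega$ into $\mathbb C^n$ such that $\operatorname{diam}\iota(\Omega)<1$ and $\theta\circ\iota=e^u\tilde P$. Here $u$ is holomorphic, and $\tilde P$ can be taken arbitrarily $C^1$-close to $P$ on $\Omega$.*

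*Proof.* For even $d\ge4$, let $\Theta_d$ be the space of entire functions satisfying
$$\theta(z+\lambda)=\exp\big(\pi d(\langle z,\lambda\rangle+|\lambda|^2/2)\big)\,\theta(z),\qquad\lambda\in\Lambda .$$
Its nonzero elements are theta functions. By Lefschetz's theorem, $\Theta_d$ is the space of sections of a very ample line bundle on $\mathbb T$ [Mu, §3]. By Bertini's theorem, its generic element is regular.

Choose $\theta_0,\dots,\theta_n\in\Theta_4$ such that $\theta_0(0)\ne0$ and $w=(\theta_1/\theta_0,\dots,\theta_n/\theta_0)$ is a coordinate system centred at $0$. For small $r>0$ put $\iota(\zeta)=w^{-1}(r\zeta)$. Take $k\ge\max(1,\deg P)$. Then $\theta^*=\theta_0^kP(w/r)$ lies in $\Theta_{4k}$, and $\theta^*\circ\iota=(\theta_0\circ\iota)^kP$. Take a regular $\theta\in\Theta_{4k}$ close to $\theta^*$. ∎

Now let $\theta$ be regular. On $\mathbb T$, the function $s^2$ has a Morse–Bott minimum along $D/\Lambda$. Fix $\eta>0$ so small that $\{s\le2\eta\}$ is a periodic tubular neighbourhood of $D$, with fibres of diameter less than $1$ and with $s$ as the fibre norm. Put $V=\{s\le\eta\}$. The normal bundle of $D$ in $\mathbb C^n$ is trivial, so we identify $V=D\times\Delta$, where $\Delta$ is the closed unit disc.

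**Lemma 5.** *There is a constant $C$ with the following property. For every compact $Y\subset M$ there are a compactly supported homeomorphism $h$ of $\mathbb C^n$ with $\|h\|\le1$, and rational functions $r_1,\dots,r_n$ without poles on $h(Y)$, such that $|r_j-\bar z_j|\le C$ on $h(Y)$.*

*Proof.* Let $h$ push $Y$ into $\{s\ge\eta\}$ along the fibres of $\{s\le2\eta\}$. The function
$$\frac1{2\kappa}\frac{\partial}{\partial z_j}\log s^2=\frac{\partial_j\theta}{2\kappa\theta}-\bar z_j$$
is periodic, hence bounded on $\{s\ge\eta\}$. Replace $\theta$ by a Taylor polynomial of high degree. ∎

The next lemma is a periodic form of the Andreotti–Frankel argument.

**Lemma 6.** *There are a constant $R_0$, a smooth flow $\varphi_t$ on $\mathbb C^n$, and a countable union $L\subset\mathbb C^n\setminus V$ of submanifolds of dimension at most $n$, such that:*

1. *$\varphi_t$ fixes $D$ pointwise, and $\|\varphi_t\|\le R_0$ for all $t$;*
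2. *if $Y$ is compact and disjoint from $L$, then $\varphi_t(Y)\subset\operatorname{int}V$ for large $t$.*

*Moreover, $\mathbb T$ is obtained from $V/\Lambda$ by attaching handles of index at least $n$.*

*Proof.* Perturb $-\log s$ periodically on $\{s>2\eta\}$ to a strictly plurisubharmonic Morse function $u$. Then $\Phi=e^{-2u}$ extends smoothly to $\mathbb T$ and equals $s^2$ on $V/\Lambda$. Its critical points outside $D/\Lambda$ are nondegenerate and have index at least $n$. This gives the last assertion.

Let $\varphi_t$ be the lifted flow of $-\nabla\Phi$, and let $L$ be the union of the stable manifolds of the lifts of these critical points. Every orbit outside $L$ enters the forward invariant open set $\operatorname{int}V$. This proves (2).

Let $Z$ be the finite set of critical values of $\Phi$. The Morse–Bott normal form and compactness give $|\nabla\Phi|\ge c\operatorname{dist}(\Phi,Z)^{1/2}$ for some $c>0$. So every orbit has length at most
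$$R_0=c^{-1}\int_0^{\max\Phi}\operatorname{dist}(y,Z)^{-1/2}\,dy<\infty .\qquad∎$$

## 4. Reduction to cubical skeleta

For positive integers $m$ and $N$, divide $[-mN,mN]^{2n}$ into cubes of side $N$. Let $T(m,N)$ be the $n$-skeleton of this subdivision.

**Proposition 7.** *For each $n\ge1$ there are a regular theta function and a constant $c$ with the following property. For every $m$ and all sufficiently large $N$, there is a topological embedding $g$ of a neighbourhood of $T(m,N)$ into $M$ with $\|g\|\le cN$. If $n\le2$, then $g$ extends to a compactly supported homeomorphism of $\mathbb C^n$ with the same bound.*

The constant $c$ is independent of $m$, but the threshold for $N$ may depend on $m$. For $n=1$, translate $D$ off the integer grid lines and take $g=\mathrm{id}$. The other cases are proved in Sections 5 and 6. We first deduce the theorems.

**Proposition 8.** *Let $X\subset\mathbb C^n$ be compact with $\dim X\le n$, and let $\varepsilon>0$. There are an embedding $e:X\to\mathbb C^n$ with $\|e\|<\varepsilon$, and rational functions $r_j$ without poles on $e(X)$, such that $|r_j-\bar z_j|<\varepsilon$ on $e(X)$. If $n\le2$, then $e$ extends to a compactly supported homeomorphism of displacement less than $\varepsilon$.*

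*Proof.* By conjugating with a dilation, it suffices to prove this for all $X$ with $\varepsilon$ replaced by a constant depending only on $n$.

Choose $m$ so that $X$ lies in $I=[-m,m]^{2n}$ at distance more than $1$ from $\partial I$. Let $T^*$ be the set of points of $I$ with at least $n+1$ real coordinates in $\mathbb Z+\frac12$. It is a polyhedron of dimension $n-1$. We first move $X$ off $T^*$ with displacement less than $1$.

- If $n=1$, then $T^*$ is finite and $X$ is nowhere dense. A small translation, cut off far away, suffices.
- If $n=2$, then $X$ is nowhere dense and separates no connected open set [HW, Theorems IV 3 and IV 4]. Subdivide the graph $T^*$ finely, and move $X$ off the vertices by a small translation. Enclose the intersections of $X$ with the edges in disjoint small convex open sets, each meeting only one edge. Inside each set, reroute the edge along a smooth arc that misses $X$. Homotopic arcs in a 4-manifold are ambient isotopic, so the rerouting is induced by a small compactly supported homeomorphism. Apply its inverse to $X$.
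- If $n\ge3$, we use Shtan'ko's theorems [Sh1, Sh2]. A compactum of dimension at most $n$ in $\mathbb R^q$, where $q\ge6$ and $n\le q-3$, has arbitrarily close re-embeddings of embedding dimension at most $n$. Such an image can be moved off any compact polyhedron of dimension at most $q-n-1$ by an arbitrarily small homeomorphism. Take $q=2n$.

Now take $N\ge C$ large, with $C$ from Lemma 5. Let $g:U\to M$ be given by Proposition 7.

Consider the flow of $-\sum_{i=1}^{2n}\sin(2\pi x_i)\,\partial/\partial x_i$, cut off outside $I$. It preserves every unit cube. Each point of $I\setminus T^*$ has at least $n$ coordinates that converge to integers under it. So it carries the compact set $X$ onto a set $X'\subset N^{-1}U$, with displacement at most $\sqrt{2n}$.

Apply Lemma 5 to $Y=g(NX')$. The map $x\mapsto N^{-1}hg(Nx)$ has displacement at most $c+1$. On the image of $X'$ we have
$$|N^{-1}r_j(Nz)-\bar z_j|\le C/N\le1.$$
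For $n\le2$, all the maps used are compactly supported homeomorphisms. ∎

**Proof of Theorem 1.** Necessity was proved in Section 2. For the converse, let $\mathcal E$ be the closure of the set of embeddings in $C(X,\mathbb C^n)$. It is a nonempty complete metric space, in which the embeddings form a dense $G_\delta$.

Let $\mathcal U_k$ consist of those $f\in\mathcal E$ for which there are rational functions $r_j$ without poles on $f(X)$ such that $|r_j-\bar z_j|<1/k$ on $f(X)$ for all $j$. This set is open, and it is dense by Proposition 8. By Baire's theorem, the embeddings lying in every $\mathcal U_k$ form a dense $G_\delta$. By the Stone–Weierstrass theorem, these are exactly the embeddings with $R(f(X))=C(f(X))$. ∎

**Proof of Theorem 2.** The homeomorphisms $h$ of $\mathbb C^2$ with $h(z)-z\to0$ at infinity form a complete space under the metric
$$\sup|h-h'|+\sup|h^{-1}-h'^{-1}|.$$
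Their inverses are uniformly continuous, so $e\circ h\to h$ in this metric as $\|e\|\to0$. Hence, by Proposition 8, the open set of those $h$ with $h|_X\in\mathcal U_k$ is dense. Baire's theorem gives $h$ with $\|h\|<\varepsilon$ and $R(h(X))=C(h(X))$. Put $h_t(z)=t\,h(z/t)$ for $0<t\le1$, and $h_0=\mathrm{id}$. ∎

## 5. Proof of Proposition 7 for $n=2$

### Tools

A *$\mathbb Z$-surface* in a 4-ball is a compact, connected, orientable, properly embedded, locally flat surface whose complement has fundamental group $\mathbb Z$. We use three results.

- **Freedman** [FQ, 11.7B]. A knot with Alexander polynomial one bounds a disc that is a $\mathbb Z$-surface.
- **Conway–Powell** [CP, Theorem 1.2]. Two $\mathbb Z$-surfaces of the same genus $g\ge3$, bounded by the same knot of Alexander polynomial one, are topologically ambient isotopic relative to the boundary of the ball.
- **Rudolph** [R1, R3]. A quasipositive Seifert surface, pushed into the 4-ball, is isotopic to a nonsingular piece of an algebraic curve in a bidisc with rounded corners. The genus one Seifert surface of the pretzel knot $P(-3,5,7)$ is quasipositive. This knot has Alexander polynomial one.

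Boundary sums of quasipositive surfaces are quasipositive, and pushed-in Seifert surfaces are $\mathbb Z$-surfaces. Take the boundary sum of three copies of the pretzel surface, and apply Lemma 4 to the resulting algebraic curve. We obtain a regular $\theta$ and a smooth 4-ball $Q$ of diameter less than $1$, with $\partial Q$ transverse to $D$, such that:

> $D\cap Q$ is a $\mathbb Z$-surface of genus $3$, and its boundary $K$ has Alexander polynomial one.

Choose a smaller ball $Q'\subset\operatorname{int}Q$ such that $Q\setminus\operatorname{int}Q'$ is a collar $S^3\times[0,1]$ meeting $D$ in $K\times[0,1]$. We call the $\Lambda$-translates of $Q$ *blocks*. They are pairwise disjoint. Each has an inner ball and a collar.

Translate $D$ so that it misses the edges of the unit grid and is transverse to its squares. Every point of $\mathbb C^2$ is within distance $1$ of $D$.

A *cord* is a smooth embedded arc that meets $D$ only at its endpoints and is not tangent to $D$ there. A *handle* along a cord $\alpha$ is an embedded copy of $\alpha\times\Delta$ meeting $D$ in its two feet $\partial\alpha\times\Delta$. *Surgery* replaces the feet by the tube $\alpha\times\partial\Delta$. We use only handles for which the orientation of $D$ extends over the tube.

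Surgery changes the fundamental group of the complement by adding one relation, which identifies meridians at the two feet [B]. It therefore turns a $\mathbb Z$-surface into a $\mathbb Z$-surface of genus one higher.

Fix $m$ and write $T=T(m,N)$. The constants $a_i$ below may depend on $m$ and $D$, but not on $N$.

### Step 1. Making the intersection numbers zero

By periodicity, each 2-cell $\sigma$ of $T$ meets $D$ in at most $a_1N^2$ points. The function $\sigma\mapsto\sigma\cdot D$ is a cellular 2-cocycle on the subdivided cube. So it equals $\delta b$ for an integral 1-cochain $b$. The cell complex is combinatorially independent of $N$. Using a fixed linear right inverse of $\delta$ on the group of cocycles, we get $|b(e)|\le a_2N^2$ for every edge $e$.

Take a small 3-ball transverse to $e$ at an interior point and disjoint from $D$. Its boundary sphere meets each 2-cell containing $e$ once, and meets no other cell. Join this sphere to $D$ by a thin tube along an arc that misses $T$.

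The resulting connected sum is isotopic to $D$, by an isotopy supported near the arc and the 3-ball. Its intersection cocycle differs from that of $D$ by $\pm\delta e^*$, where $e^*$ is the cochain dual to $e$. We can choose the sign by orienting the sphere.

Perform this move $|b(e)|$ times for each $e$, with signs chosen to cancel $\delta b$. The supports can be taken pairwise disjoint and of diameter less than $3$. Inverting the isotopy gives a compactly supported diffeomorphism $k$ with $\|k\|\le3$ and the following properties. The edges of $k(T)$ miss $D$. Each 2-cell $k(\sigma)$ meets $D$ transversely, in at most $a_3N^2$ points, with algebraic sum zero.

### Step 2. Removing the intersections by surgery

In the interior of each $k(\sigma)$, pair the intersection points of opposite signs by disjoint cords. Choose a tubular neighbourhood of the cell in which $D$ is a union of fibres. Restricting it to these cords gives handles, which can be as thin as we like. They respect orientations because the paired signs are opposite. Surgery on all of them turns $D$ into a surface disjoint from $k(T)$.

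For each $\sigma$, add at most two further cords, disjoint from $k(T)$, so that the number of cords belonging to $\sigma$ is divisible by $3$. Give them thin handles disjoint from $k(T)$. We may assume that all cords are disjoint and that those belonging to $\sigma$ lie within distance $4$ of $\sigma$.

Divide the cords of each cell into triples. A cube of side $N$ has $24$ two-dimensional faces, which together carry at most $a_4N^2$ triples. It contains at least $(N-2R_0-25)^4$ blocks at distance more than $R_0+10$ from its boundary.

So for large $N$ we can assign a separate block to each triple. The block lies in a cube having the corresponding $\sigma$ as a face, and its distance from $T$ exceeds $R_0+10$. Call these blocks *selected*.

### Step 3. Moving the cords into the blocks

**Claim.** *There is a compactly supported diffeomorphism $\psi$ that preserves $D$ and its orientation, is the identity on the inner balls of all selected blocks, and carries each cord into the open collar of its block. For large $N$ it satisfies $\|\psi\|\le c_0N$, where $c_0$ is an absolute constant.*

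*Proof.* Since $\dim L\le2$, a small isotopy fixed near $D$ moves the cords off $L$. Next apply the flow of Lemma 6, with its vector field cut off between distances $R_0+5$ and $R_0+6$ from $T$. These two moves preserve $D$, fix the selected blocks, and have total displacement at most $R_0+1$.

Each cord now lies in $\operatorname{int}V$. Write it as
$$u\mapsto(x(u),v(u))\in D\times\Delta,\qquad 0\le u\le1,$$
where $v$ vanishes exactly at $u=0,1$ and has nonzero derivative there.

Any two points of $D$ are joined by a path in $D$ within distance $R_0+2$ of the segment between them. To see this, perturb the segment off $L$, flow it into $V$, and project to $D$. Use such a path $\gamma$ to join $x(0)$ to a point of $D$ in the open collar of the assigned block. The curve $D$ meets each collar in a connected annulus, so we can reroute $\gamma$ to avoid the inner balls of all selected blocks.

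Now deform the cord in three stages:

1. multiply $v$ by a positive factor decreasing from $1$ to a small number;
2. contract the path $x$ along its image to the constant path at $x(0)$;
3. move this constant path along $\gamma$.

If the factor is small enough, this homotopy misses the selected inner balls and ends in the required open collar. For large $N$, it stays in the open ball $U_\sigma$ of radius $4N$ about the centre of $\sigma$. At every time, the path meets $D$ only at its endpoints and is not tangent to $D$ there.

A generic one-parameter family of such paths consists of embedded arcs disjoint from all the other cords. The dimension counts are $1+1+1<4$ for interior points and $0+0+1<2$ for endpoints on $D$. So a small perturbation makes the homotopy an isotopy of cords. It extends to an ambient isotopy that preserves $D$, fixes the other cords and the selected inner balls, and is supported in $U_\sigma$.

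It remains to bound the total displacement. Divide the balls $U_\sigma$ into $\nu$ families, each consisting of pairwise disjoint balls, where $\nu$ is an absolute constant. Move the cords one at a time, completing one family before starting the next. All the moves for one family together displace points by at most $8N$. Hence $\|\psi\|\le R_0+1+8\nu N$. ∎

### Step 4. Trading handles

Choose the handles of Step 2 so thin that $\psi$ carries each into the open collar of its block. Let $\Sigma$ be the surface obtained from $D$ by two operations:

- perform surgery on all these handles;
- in the inner ball of each selected block, replace $D$ by a Freedman disc with the same boundary.

The selected blocks miss $k(T)$, so $\Sigma\cap k(T)=\emptyset$.

The surface $\psi(\Sigma)$ coincides with $D$ outside the selected blocks. In each selected block it is a $\mathbb Z$-disc with three handles added. So there it is a $\mathbb Z$-surface of genus $3$ with the same boundary as $D$.

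By the Conway–Powell theorem, there is a homeomorphism $\chi$, supported in the selected blocks and preserving each of them, with $\chi\psi(\Sigma)=D$. Put $g=\chi\psi k$. Then
$$g(T)\cap D=\chi\psi\big(k(T)\cap\Sigma\big)=\emptyset,\qquad\|g\|\le c_0N+4 .$$
Since $D$ is closed, $g$ maps a neighbourhood of $T$ into $M$. ∎

## 6. Proof of Proposition 7 for $n\ge3$

We immerse a neighbourhood of the skeleton in $M$ and then remove the double points by Whitney moves inside $M$.

### Weighted intersection numbers

Consider oriented $n$-manifolds $S,S'$ immersed transversely in $M$. Suppose they carry continuous branches $\ell,\ell'$ of $\log\theta$. Give an intersection point $(x,x')\in S\times S'$ the *weight* $\pm t^k$, where the sign is the intersection sign and
$$k=\frac{\ell(x)-\ell'(x')}{2\pi i}\in\mathbb Z .$$
Let $\lambda(S,S')\in\mathbb Z[t,t^{-1}]$ be the sum of the weights. A double point of a single manifold also has a weight, once its two sheets are ordered.

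**Lemma 9.** *There are a regular theta function, a ball $Q$ of diameter less than $1$, and submanifolds $A,B\subset Q\cap M$ with the following properties. Each of $A$ and $B$ is a disjoint union of two embedded $n$-spheres with trivial normal bundles. For suitable orientations and branches of $\log\theta$, we have $\lambda(A,B)=1-t$.*

*Proof.* Take two round $n$-spheres $A_1,B_1\subset\mathbb R^{2n}$ meeting transversely in two points. The two signs are opposite. Let $\gamma_1$ be a loop running from one point to the other in $A_1$, and back in $B_1$.

A regular neighbourhood $W$ of $A_1\cup B_1$ has handles of indices $0,1,n,n$, and $\gamma_1$ generates $H_1(W)=\mathbb Z$. By [CE, Theorem 1.2], a compact domain in $\mathbb C^n$, $n\ge3$, with no handles of index greater than $n$ is smoothly isotopic to a rationally convex domain. So, after an isotopy, $W$ is rationally convex.

Then $W$ is the maximal ideal space of $R(W)$. By the Arens–Royden theorem [Ga, III.7], some invertible element of $R(W)$ has winding number $1$ along $\gamma_1$. Approximating it by a rational function gives polynomials $p,q$, without zeros on $W$, whose winding numbers along $\gamma_1$ are $a+1$ and $a$ for some integer $a$.

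Let $A_2,B_2,\gamma_2$ be a distant translate of $A_1,B_1,\gamma_1$. The union of two disjoint closed balls is polynomially convex. So there is a polynomial $P$ that approximates $p$ on the first configuration and the translate of $q$ on the second.

Apply Lemma 4 to $P$ and a ball containing both configurations, and transport the spheres by $\iota$. The winding numbers of $\theta$ along the two loops are $a+1$ and $a$. Changing orientations and branches multiplies $\lambda(A_i,B_i)$ by an arbitrary unit $\pm t^j$. We may therefore arrange
$$\lambda(A_1,B_1)=t^{-a}(1-t^{a+1}),\qquad\lambda(A_2,B_2)=-t^{-a}(1-t^a).$$
The sum is $1-t$. Put $A=A_1\cup A_2$ and $B=B_1\cup B_2$. ∎

Fix this $\theta$, and again call the $\Lambda$-translates of $Q$ *blocks*. A lattice translation multiplies $\theta$ by a nowhere zero entire function, so every block contains such a pair $A,B$. For $q\in\mathbb Z[t,t^{-1}]$, take disjoint parallel copies of $A$ with suitable orientations and branches. This gives an embedded union of spheres $A_q$ with
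$$\lambda(A_q,B)=(1-t)q.\tag{1}$$

**Lemma 10.** *A loop in $M$ along which $\theta$ has winding number zero bounds a singular disc in $M$ within distance $R_0+2$ of its convex hull.*

*Proof.* Span the loop by a disc in its convex hull. Since $2+n<2n$, we can perturb the loop and the disc off $L$. Flow them into $V$. During this process the loop stays in $M$.

Write the resulting disc as $(x,v):\Delta\to D\times\Delta$. Up to sign, the winding numbers of $v$ and of $\theta$ on its boundary both equal its intersection number with $D$. So both vanish. Replace $v$ by a nowhere zero $\Delta$-valued function with the same boundary values. ∎

Fix $m$ and write $T=T(m,N)$. All $O(N)$ bounds below are independent of $m$.

### Step 1. A map $T\to M$ of bounded displacement

By Lemma 6, $\mathbb T$ is obtained from $V/\Lambda$ by attaching $n$-handles and then handles of higher index. Let $E\subset M$ be the preimage of the cores of the $n$-handles. It is a periodic union of disjoint $n$-discs with boundaries on $\partial V$.

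The image in $\mathbb T$ of the $n$-skeleton of the unit grid is a finite $n$-complex. It can therefore be deformed into $(V\cup E)/\Lambda$. Lifting this homotopy gives a map $T\to V\cup E$ whose displacement is bounded independently of $m$ and $N$.

Next map $V=D\times\Delta$ into $M$ by $(x,v)\mapsto(x,1)$. On the boundary of each disc of $E$, the coordinate $v$ is a map $S^{n-1}\to\partial\Delta$. It is null-homotopic because $n\ge3$. Inserting a null-homotopy in a collar of each disc extends our map to $V\cup E\to M$, with bounded displacement.

The composite is a map $f:T\to M$ with $\|f\|\le R_1$, where $R_1$ is independent of $m$ and $N$.

### Step 2. An immersion

Extend $f$ to a neighbourhood of $T$. The maps $(1-u)\,\mathrm{id}+uf$, $0\le u\le1$, with the identity matrix as formal derivative, form a family of formal immersions. It is a genuine immersion at $u=0$.

Apply the parametric $C^0$-dense h-principle for immersions near a polyhedron of positive codimension [EM, 7.2.1]. It gives a family $g_u$ of local diffeomorphisms, defined near $T$, such that
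$$g_0=\mathrm{id},\qquad\|g_u\|\le R_1+1,\qquad g_1(T)\subset M.$$

Take the family generic and put $g=g_1$. Then $g|_T$ is injective except for finitely many transverse double points between interior points of $n$-cells.

Call two closed cells *adjacent* if they intersect; a cell is adjacent to itself. Nonadjacent cells are at distance at least $N$. So for large $N$, only adjacent cells can meet under any $g_u$.

Orient the $n$-cells and choose a branch of $\log(\theta\circ g)$ on each. From now on we change $g$ only in the interiors of $n$-cells, viewed as immersed discs with normal framings. After each such change, the framings again extend $g$ to a local diffeomorphism near $T$.

We use the following operation. Let $S\subset M$ be an embedded oriented $n$-sphere with trivial normal bundle and a branch of $\log\theta$. To *add $S$ to a cell $\sigma$*, take the oriented connected sum of $g(\sigma)$ and $S$ along a thin tube around an arc in $M$.

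Since $1+n<2n$, the interior of the arc can avoid $g(T)$ and all the spheres in use, including those in the blocks. So the tube creates no double points. By letting the arc wind around a meridian of $D$, we make the branch on $\sigma$ continue to the given branch on $S$. The arc can be kept within bounded distance of a segment. The normal framing near $\partial\sigma$ extends over the connected sum, because $S$ has trivial normal bundle.

### Step 3. Cancelling the ordinary intersection numbers

For $n$-cells $\sigma,\tau$, let $w(\sigma,\tau)$ be the algebraic number of double points between them. If $\sigma=\tau$ and $n$ is odd, count modulo $2$. We make all these numbers zero by van Kampen's argument (see [FKT, §2]).

They are zero for $g_0$. All the $g_u$ are local diffeomorphisms, so their double points stay away from the diagonal of $T\times T$. Hence the numbers $w$ change only at the finitely many times when an $n$-cell $\tau$ passes through an $(n-1)$-cell $e$.

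Such a passage has the same effect on these numbers as adding to $\tau$ a small, suitably oriented $n$-sphere linking $e$. This sphere meets each $n$-cell containing $e$ once, and meets no other cell.

For each passage, add to $\tau$ a small linking sphere of $g(e)$ with the opposite orientation. These spheres lie in $M$, and we take them disjoint. Now every $w(\sigma,\tau)$ is zero. Since $e$ and $\tau$ are adjacent, double points still occur only between adjacent cells.

### Step 4. Cancelling the weighted intersection numbers

Order each pair of distinct adjacent $n$-cells $\sigma,\tau$, and put $p_{\sigma\tau}=\lambda(\sigma,\tau)$.

For a single cell $\sigma$, order the sheets at each of its double points so that the signs sum to zero. For even $n$, any ordering works. For odd $n$, the number of double points is even and reversing an ordering reverses the sign. Let $p_{\sigma\sigma}$ be the sum of the weights.

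In all cases $p_{\sigma\tau}(1)=0$. So $p_{\sigma\tau}=-(1-t)q_{\sigma\tau}$ for a Laurent polynomial $q_{\sigma\tau}$.

The number of adjacent pairs at a vertex is bounded in terms of $n$. So for large $N$ we can assign a separate block to each pair, including the pairs with $\sigma=\tau$. Choose it at distance more than $R_1+2$ from $T$, in a cube containing a common vertex of the pair.

In this block, add the components of $A_{q_{\sigma\tau}}$ to $\sigma$ and the components of $B$ to $\tau$. Order the new double points with the $A$-sheet first. By (1), the total weight for every pair is now zero. Each cell has been changed only within distance $O(N)$ of its original position.

### Step 5. Whitney moves

The ordered double points between $\sigma$ and $\tau$ can now be matched in pairs $(x,y)$, $(x',y')$ with weights $t^k$ and $-t^k$. Join $x$ to $x'$ in the interior of $\sigma$, and $y$ to $y'$ in the interior of $\tau$. Since $n\ge3$, all these arcs can be chosen disjoint.

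Their images form Whitney loops. The winding number of $\theta$ along each loop is zero, because the two exponents agree. By Lemma 10, each loop bounds a disc in $M$ within distance $O(N)$ of the two cells.

Since $4<2n$ and $2+n<2n$, general position makes these discs embedded and pairwise disjoint, with interiors disjoint from $g(T)$. The paired signs are opposite, so the Whitney trick [Mi, §6] removes each pair by a regular homotopy supported near its disc. This takes place in $M$ and carries the normal framings along.

We obtain a local diffeomorphism $g$ from a neighbourhood of $T$ into $M$ that is injective on $T$ and has displacement $O(N)$. Since $T$ is compact, $g$ is injective on a smaller neighbourhood. This completes the proof of Proposition 7, and with it the proofs of Theorems 1 and 2. ∎
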